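\documentclass[10pt,journal]{IEEEtran}

\usepackage{amsmath,amssymb,cite}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\capa}{\mathrm{CAP}}
\newcommand{\indx}{\mathrm{INDEX}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}
\sloppy

\title{Graphs with Bounded Independence Number and Polynomial Broadcast Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The independence number $\alpha$ of a side information graph is the basic
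lower bound on its broadcast rate $\beta$, the optimal length of an index
code when nonlinear codes and arbitrarily large alphabets are allowed. The
largest ratio $\beta/\alpha$ previously known for $n$-vertex graphs is about
$n^{0.139}$, and in those examples $\alpha$ itself grows polynomially. We
show that $\beta$ is not bounded by any function of $\alpha$. We give
explicit graphs with $\alpha=2$ and $\beta\ge \frac12 n^{1/3}$, and for
every $s\ge2$ we find graphs with $\alpha\le s$ and
$\beta\ge\frac16 n^{1/2-1/(s+2)}$. This raises the known ratio to
$\Omega(\sqrt n/\log n)$. The broadcast rate is unbounded even among graphs
whose Lov\'asz number is at most $9$. The proofs are phrased using the duality between
index codes and locally recoverable storage codes.

In the same language we show that, for almost all graphs, every index code
must transmit at least $(\frac16-o(1))\log_2^2 n$ bits. For a fixed alphabet
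this improves the logarithmic bound given by the independence number.
\end{abstract}

\section{Introduction}

In the index coding problem \cite{birk,bbjk}, every vertex of a graph $G$ is
a receiver that wants one message and already has the messages of its
neighbors. A sender who holds all the messages wishes to satisfy everybody
with one short broadcast. The best ratio of the broadcast length to the
message length is the {\em broadcast rate} $\beta(G)$ \cite{alon}. Receivers
that form an independent set have none of each other's messages, and so
\begin{equation}\label{eq:basic}
\beta(G)\ge\alpha(G),
\end{equation}
where $\alpha(G)$ is the independence number.

How far from the truth can \eqref{eq:basic} be? For {\em linear} codes a good
deal is known. The optimal length of a scalar linear code is the minrank of
the graph \cite{bbjk}. For a random graph it has order $n/\log n$
\cite{grw}, while $\alpha$ is logarithmic, and it can be polynomial in $n$
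even when the Lov\'asz number $\vartheta\ge\alpha$ is bounded \cite{haviv}.
None of this bounds $\beta$ from below, because Lubetzky and Stav \cite{ls}
showed that nonlinear codes can be shorter than linear ones by a factor
$n^{1-o(1)}$.

Much less is known about general codes. Blasiak, Kleinberg and Lubetzky
\cite{bkl11,bkl13} bounded $\beta$ by linear programs built from entropy
inequalities, and studied its distance from $\alpha$. The pentagon has
$\alpha=2$ and $\beta=5/2$, and they proved that its lexicographic powers
satisfy
\begin{equation}\label{eq:bkl}
\beta(G)/\alpha(G)\ge n^{1-2\log_5 2}\approx n^{0.139}.
\end{equation}
To our knowledge this is the largest gap on record. Taking powers makes
$\alpha$ grow polynomially as well, so it leaves open whether $\beta$ is
bounded by some function of $\alpha$, and even whether it is bounded when
$\alpha=2$. Over one fixed alphabet, a short index code forces the complement
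of $G$ to have small chromatic number (see \cite{langberg}). That argument
gives at most logarithmic growth, and it gives nothing as the alphabet grows.

In this paper we answer the question: the broadcast rate can be polynomially
large when $\alpha=2$. We phrase the proof using the duality of Mazumdar
\cite{mazumdar} between index codes and {\em storage codes}, in which the
symbol at each vertex can be recovered from the neighbors. It builds on
\cite{alon} and is related to the guessing games of \cite{riis}. By this
duality it suffices to show that every storage code has large redundancy. In
\cite{mazumdar} redundancy is found by peeling off, one at a time, vertices
whose contents are determined by the remaining ones. This is a single
telescoping sum of entropies, and it gives exactly \eqref{eq:basic}. We
arrange many telescoping sums in two families, so that the error made by a
sum in the first family is paid for by sums in the second.

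Several ingredients have precedents. Submodularity of entropy is the tool of
\cite{bkl11,bkl13}, and Csirmaz \cite{csirmaz} used it along a chain of sets
to bound shares in secret sharing. The graphs of Sections~\ref{sec:two}
and~\ref{sec:bounded} are variants of the Ramsey graphs of Codenotti,
Pudl\'ak and Resta \cite{cpr} and of Kostochka, Pudl\'ak and R\"odl
\cite{kpr}, whose vertices are the edges of an ordered bipartite graph. In
\cite{cpr} such graphs come with matrices of rank $O(n^{2/3})$, which can be
used against linear codes. Our contribution is a bound that holds for all
codes.

\subsection{Results and organization}

The remaining sections are as follows.

\begin{itemize}
\item {\em Duality:} Section~\ref{sec:model} defines the two kinds of codes
and recalls the part of the duality that we need.

\item {\em A general lower bound:} In Section~\ref{sec:bound} we attach a
side information graph to any bipartite graph $\Gamma$ with ordered edges. We
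prove that its broadcast rate is at least half the average degree of $\Gamma$
(Thm.~\ref{thm:main}).

\item {\em Separations:} Section~\ref{sec:constructions} makes three choices
of $\Gamma$. The first gives explicit graphs with $\alpha=2$ and
$\beta=\Theta(n^{1/3})$ (Thm.~\ref{thm:two}). The second gives $\alpha\le s$
and $\beta\ge\frac16n^{1/2-1/(s+2)}$ (Thm.~\ref{thm:s}), and improves
\eqref{eq:bkl} to $\Omega(\sqrt n/\log n)$. The third gives $\vartheta\le 9$
and $\beta\ge 2^{\sqrt{2\log_2 n}-4}$ (Thm.~\ref{thm:theta}). We do not
determine the largest possible ratio $\beta/\alpha$. Its exponent is now
known to lie between $1/2$ and $1$.

\item {\em Random graphs:} In Section~\ref{sec:random} we make partial
progress on the length of nonlinear codes for the random graph, a problem
discussed in \cite{ls,hl,grw}. For any fixed alphabet we raise the lower
bound from $\Omega(\log n)$ to $\Omega(\log^2 n)$ (Thm.~\ref{thm:random}).
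The upper bound remains $O(n/\log n)$.
\end{itemize}

\section{Index codes and storage codes}\label{sec:model}

Let $G$ be a simple undirected graph with vertex set $V$, $|V|=n$, and let
$N(v)$ be the set of neighbors of $v$. The alphabet is $\zz_q$, where $q\ge2$
is any integer. For $x\in\zz_q^V$ and $A\subseteq V$ we write $x_A$ for the
restriction of $x$ to $A$.

\begin{definition}
An {\em index code} for $G$ is a map $E:\zz_q^V\to\cM$ into a finite set such
that, for every $v$, the symbol $x_v$ is a function of $E(x)$ and $x_{N(v)}$.
Its length is $\log_q|\cM|$. The least length of an index code is
$\indx_q(G)$, and the {\em broadcast rate} is
$$
\beta(G)=\inf_{q\ge2}\indx_q(G).
$$
\end{definition}

A code for vectors of symbols is a code over a larger alphabet, so vector
codes are included. All our bounds on $\beta$, upper and lower, hold for each
$q$ separately. They are therefore unchanged if the infimum is taken only
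over powers of two, as it is in \cite{alon}.

\begin{definition}
A {\em storage code} for $G$ is a nonempty set $\cC\subseteq\zz_q^V$ such
that, for every $v$, any two codewords that agree on $N(v)$ also agree at
$v$. Its {\em redundancy} is $n-\log_q|\cC|$. The largest value of
$\log_q|\cC|$ is the {\em storage capacity} $\capa_q(G)$.
\end{definition}

We use two facts from \cite{mazumdar}, and include their short proofs.

\begin{proposition}\label{prop:dual}
For every $G$ and $q$:
\begin{enumerate}
\item[(a)] $\indx_q(G)\ge n-\capa_q(G)$;
\item[(b)] if $\cC$ is a storage code, then so is $\cC+a$ for every
$a\in\zz_q^V$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
An index code $E$ has a fiber with at least $q^n/|\cM|$ elements. On this
fiber $E(x)$ is constant, so $x_{N(v)}$ determines $x_v$. This proves (a).
Part (b) holds because a translation does not change the set of coordinates
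on which two words agree.
\end{IEEEproof}

Conversely, translates of a storage code cover $\zz_q^V$ economically. This
shows that (a) is an equality up to a term that vanishes as $q\to\infty$
\cite{alon,mazumdar}. Thus nothing is lost by studying $\beta$ through
storage codes.

\begin{example}\label{ex:clique}
Suppose that $V$ is partitioned into $m$ cliques. The sender can broadcast
the sum of the symbols in each clique, so $\beta(G)\le m$. The words for
which all these sums vanish form a storage code of redundancy $m$.
\end{example}

\section{A lower bound from edge-ordered graphs}\label{sec:bound}

Let $\Gamma$ be a simple bipartite graph with parts $P$ and $L$, whose
elements we call {\em points} and {\em lines}. Let $V$ be its nonempty edge
set, equipped with a linear order $<$. An edge $v$ has a point $p(v)$ and a
line $l(v)$. Put
\begin{align}
A_v&=\{u\in V:\ u<v,\ l(u)=l(v)\},\label{eq:A}\\
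F_v&=\bigcup_{w<v,\ p(w)=p(v)}A_w.\label{eq:F}
\end{align}
In other words, $u\in F_v$ when there is an edge $w$ with $u<w<v$ that shares
its line with $u$ and its point with $v$.

\begin{definition}\label{def:G}
The graph $G_\Gamma$ has vertex set $V$. Two vertices $u<v$ are
{\em non-adjacent} if and only if $u\in F_v$.
\end{definition}

\begin{theorem}\label{thm:main}
Over any alphabet, every storage code for $G_\Gamma$ has redundancy at least
$|V|/(|P|+|L|)$. Consequently,
\begin{equation}\label{eq:main}
\beta(G_\Gamma)\ge\frac{|V|}{|P|+|L|}.
\end{equation}
\end{theorem}

The proof uses a set function that measures how much of the redundancy of a
code is carried by a given set of vertices.

\subsection{The redundancy carried by a set}

Let $\cC$ be a storage code of redundancy $k$ for a graph $G$, and let $X$ be
a uniformly random codeword. With entropies taken to base $q$, define
\begin{equation}\label{eq:f}
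f(A)=|A|-H(X_A\mid X_{V\setminus A}),\qquad A\subseteq V,
\end{equation}
and write $f(A\mid B)=f(A\cup B)-f(B)$.

\begin{lemma}\label{lem:f}
For all $A,B,D\subseteq V$ and $v\in V$:
\begin{enumerate}
\item[(a)] $f(\emptyset)=0$ and $f(A)\le k$;
\item[(b)] $f(A\mid D)\le f(A\mid B)+f(B\mid D)$;
\item[(c)] $f(\{v\}\mid A)=1$ if $A$ contains neither $v$ nor a neighbor of
$v$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
We have $f(A)=|A|-H(X_V)+H(X_{V\setminus A})$. Hence, for $v\notin A$,
\begin{equation}\label{eq:increment}
f(\{v\}\mid A)=1-H\big(X_v\mid X_{V\setminus(A\cup\{v\})}\big).
\end{equation}
This is nonnegative, so $f$ is nondecreasing. Since $f(\emptyset)=0$ and
$f(V)=n-\log_q|\cC|=k$, part (a) follows.

Enlarging $A$ removes variables from the conditioning in
\eqref{eq:increment}, and $f(\{v\}\mid A)=0$ once $v\in A$. So
$f(\{v\}\mid A)$ is nonincreasing in $A$. Adding the elements of $A$ one at a
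time, we obtain $f(A\mid B\cup D)\le f(A\mid B)$. Therefore
\begin{align*}
f(A\mid D)&\le f(A\cup B\cup D)-f(D)\\
&=f(A\mid B\cup D)+f(B\mid D)\\
&\le f(A\mid B)+f(B\mid D),
\end{align*}
which is (b).

In case (c), the conditioning in \eqref{eq:increment} includes $X_{N(v)}$.
This determines $X_v$, so the conditional entropy is zero.
\end{IEEEproof}

\begin{remark}
If $\{v_1,\dots,v_s\}$ is independent, then by (c) each of the $s$ increments
$f(\{v_i\}\mid\{v_1,\dots,v_{i-1}\})$ equals $1$. Their sum telescopes and is
at most $k$. This is the peeling argument of \cite{mazumdar}. Below we
telescope along sets that need not be independent.
\end{remark}

\subsection{The two families of sums}

\begin{IEEEproof}[Proof of Thm.~\ref{thm:main}]
Let $f$ be the function \eqref{eq:f} of a storage code for $G_\Gamma$ with
redundancy $k$. The set $F_v$ contains neither $v$ nor a neighbor of $v$. By
parts (c) and (b) of Lemma~\ref{lem:f},
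\begin{equation}\label{eq:split}
1=f(\{v\}\mid F_v)\le f(\{v\}\mid A_v)+f(A_v\mid F_v).
\end{equation}

We sum the first term on the right over one line. Let $v_1<\dots<v_d$ be the
edges at a fixed line. Then $A_{v_i}=\{v_1,\dots,v_{i-1}\}$, and so
\begin{equation}\label{eq:lines}
\sum_{i=1}^d f(\{v_i\}\mid A_{v_i})=f(\{v_1,\dots,v_d\})\le k.
\end{equation}

We sum the second term over one point. Let $v_1<\dots<v_d$ now be the edges
at a fixed point. Then $F_{v_i}=A_{v_1}\cup\dots\cup A_{v_{i-1}}$ by
\eqref{eq:F}, and so
\begin{equation}\label{eq:points}
\sum_{i=1}^d f(A_{v_i}\mid F_{v_i})=f(A_{v_1}\cup\dots\cup A_{v_d})\le k.
\end{equation}

Each edge has exactly one line and one point. Adding \eqref{eq:split} over
all $v\in V$ and applying \eqref{eq:lines} and \eqref{eq:points} gives
$|V|\le k|L|+k|P|$. The bound \eqref{eq:main} now follows from
Prop.~\ref{prop:dual}(a).
\end{IEEEproof}

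\section{Constructions of separating graphs}\label{sec:constructions}

The bound \eqref{eq:main} depends only on the density of $\Gamma$. We now
choose dense graphs $\Gamma$ for which $G_\Gamma$ has no large independent
set.

In the first two constructions we fix arbitrary linear orders on $P$ and $L$.
The edges are ordered {\em lexicographically}: first by their lines, and
edges with the same line by their points. A {\em staircase of size $s$} in
$\Gamma$ consists of points $p_1<\dots<p_s$ and lines $l_1<\dots<l_s$ such
that $(p_j,l_i)$ is an edge whenever $i\le j+1$. The number of these required
edges is
\begin{equation}\label{eq:e}
e_s=\sum_{j=1}^s\min\{j+1,s\}=\frac{s^2+3s-2}{2}.
\end{equation}

\begin{lemma}\label{lem:stair}
Suppose that the edges of $\Gamma$ are ordered lexicographically and that
$\Gamma$ has no staircase of size $s$. Then $\alpha(G_\Gamma)\le s$.
\end{lemma}
\begin{IEEEproof}
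Suppose that $v_0<v_1<\dots<v_s$ are independent, and write
$v_i=(a_i,b_i)\in P\times L$. For $i<j$ we have $v_i\in F_{v_j}$. This means
that $w=(a_j,b_i)$ is an edge and $v_i<w<v_j$. The first inequality gives
$a_i<a_j$, and the second gives $b_i<b_j$. In particular $(a_j,b_i)$ is an
edge for all $i\le j$. So the points $a_1,\dots,a_s$ and the lines
$b_0,\dots,b_{s-1}$ form a staircase of size $s$.
\end{IEEEproof}

\subsection{Independence number two}\label{sec:two}

\begin{theorem}\label{thm:two}
For every odd prime $m$ there is an explicit graph $G$ on $n=m^3$ vertices
with $\alpha(G)=2$ and
$$
\tfrac12\,n^{1/3}\le\beta(G)\le n^{1/3}.
$$
\end{theorem}
\begin{IEEEproof}
Let $P=\ff_m^2$, let $L$ be the set of the $m^2$ lines $y=ax+b$, and join
each line to its $m$ points. Order the $m^3$ edges lexicographically, and let
$G=G_\Gamma$. By Thm.~\ref{thm:main}, $\beta(G)\ge m^3/(2m^2)=m/2$.

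A staircase of size $2$ consists of two points that lie on two common lines,
and there is no such configuration. Hence $\alpha(G)\le2$ by
Lemma~\ref{lem:stair}. Equality holds because $\beta(G)>1$, so that $G$ is
not complete.

Finally, if $u<v$ are non-adjacent, then $l(u)$ and $l(v)$ are distinct lines
through $p(v)$, so they have different slopes. The $m$ slopes therefore
partition $V$ into $m$ cliques, and $\beta(G)\le m$ by
Example~\ref{ex:clique}.
\end{IEEEproof}

\subsection{Bounded independence number}\label{sec:bounded}

Longer staircases are easier to avoid. This allows $\Gamma$ to be almost
complete on the logarithmic scale.

\begin{theorem}\label{thm:s}
For all integers $n\ge1$ and $s\ge2$ there is a graph $G$ on $n$ vertices
with $\alpha(G)\le s$ and
$$
\beta(G)\ge\tfrac16\,n^{\frac12-\frac1{s+2}}.
$$
\end{theorem}
\begin{IEEEproof}
We use the deletion method. Set
$$
\gamma=\frac{s+4}{2s+4},\qquad m=\lceil(2n)^\gamma\rceil,\qquad
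\pi=m^{-4/(s+4)}.
$$
Then $\pi m^2=m^{1/\gamma}\ge2n$. Also $m\le 3n^\gamma$, since $\gamma<1$.

Take $m$ points and $m$ lines, and include each of the $m^2$ possible edges
independently with probability $\pi$. By \eqref{eq:e},
$e_s-1=(s+4)(s-1)/2$, so $\pi^{e_s-1}=m^{-(2s-2)}$. The expected number of
staircases of size $s$ is therefore
$$
\binom ms^2\pi^{e_s}\le\frac{m^{2s}\pi^{e_s}}{(s!)^2}
=\frac{\pi m^2}{(s!)^2}\le\frac{\pi m^2}{4}.
$$
Hence, for some outcome, the number of edges exceeds the number of staircases
by at least $\frac34\pi m^2\ge n$. Delete one required edge from every
staircase, and then delete further edges until exactly $n$ are left.

Call the resulting graph $\Gamma$, and order its edges lexicographically. It
has no staircase of size $s$, so $\alpha(G_\Gamma)\le s$ by
Lemma~\ref{lem:stair}. By Thm.~\ref{thm:main},
$$
\beta(G_\Gamma)\ge\frac n{2m}\ge\frac16\,n^{1-\gamma},
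$$
and $1-\gamma=\frac12-\frac1{s+2}$.
\end{IEEEproof}

For $s=\lceil\log_2n\rceil$ we have $n^{1/(s+2)}\le2$. This gives the
following improvement of \eqref{eq:bkl}.

\begin{corollary}\label{cor:gap}
For every $n\ge3$ there is a graph $G$ on $n$ vertices with
$\alpha(G)\le\lceil\log_2n\rceil$ and $\beta(G)\ge\sqrt n/12$.
\end{corollary}

\begin{remark}
For fixed $s$, Ramsey's theorem covers any graph with $\alpha\le s$ by
$O(n^{1-1/s})$ cliques. So the largest broadcast rate of a graph with
$\alpha=2$ lies between the orders $n^{1/3}$ and $n^{1/2}$.
Thm.~\ref{thm:main} alone cannot give an exponent above $1/2$ for any graph.
Indeed $|V|\le|P||L|$, so the right side of \eqref{eq:main} is at most
$\frac12\sqrt{|V|}$.
\end{remark}

\subsection{Bounded Lov\'asz number}\label{sec:theta}

An {\em orthonormal representation} of $G$ assigns real unit vectors $y_v$ to
the vertices so that distinct non-adjacent vertices get orthogonal vectors.
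The Lov\'asz number $\vartheta(G)$ is the minimum of
$\max_v\langle c,y_v\rangle^{-2}$ over all such representations and all unit
vectors $c$. It is at least the Shannon capacity of $G$, which in turn is at
least $\alpha(G)$ \cite{lovasz}. We show that neither of these larger
parameters controls the broadcast rate. For scalar linear codes over a fixed
field, a polynomial separation was proved by Haviv \cite{haviv}.

\begin{theorem}\label{thm:theta}
For infinitely many $n$ there is an explicit graph $G$ on $n$ vertices with
$\vartheta(G)\le9$ and $\beta(G)\ge2^{\sqrt{2\log_2n}-4}$.
\end{theorem}
\begin{IEEEproof}
Fix $h\ge3$, and let $\Lambda$ be the set of column vectors in $\ff_2^h$ with
first coordinate $1$. Any three distinct elements of $\Lambda$ are linearly
independent. Let $P$ and $L$ be two copies of the space of symmetric
$h\times h$ matrices over $\ff_2$. Join $p$ to $l$ when
$p+l=\lambda\lambda^T$ for some $\lambda\in\Lambda$. The vector $\lambda$ is
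the diagonal of $p+l$, and we call it the {\em label} of the edge. Distinct
edges with a common endpoint have distinct labels. Fix an order on $\Lambda$,
and order the edges by their labels, breaking ties arbitrarily. Let
$G=G_\Gamma$.

The graph $\Gamma$ is regular of degree $2^{h-1}$, so $\beta(G)\ge2^{h-2}$ by
Thm.~\ref{thm:main}. Moreover
$$
\log_2n=\frac{h(h+1)}2+h-1\le\frac{(h+2)^2}2,
$$
which gives the stated bound on $\beta$.

To bound $\vartheta$, assign to each $h\times h$ binary matrix $M$ the real
unit vector
$$
\phi(M)=2^{-h/2}\sum_{x\in\ff_2^h}b_{(x,Mx)},
$$
where the $b_{(x,y)}$, for $x,y\in\ff_2^h$, are orthonormal. The inner
product of $\phi(M)$ and $\phi(M')$ is the fraction of $x$ with $Mx=M'x$.
That is,
\begin{equation}\label{eq:inner}
\langle\phi(M),\phi(M')\rangle=2^{-\rank(M+M')}.
\end{equation}
For an edge $v=(p,l)$ put $z_v=\phi(p)-\phi(l)$. Since $p+l$ has rank one,
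$\|z_v\|^2=2-2\cdot\frac12=1$.

Now let $u=(p',l')$ and $v=(p,l)$ be non-adjacent in $G$, with $u<v$. Then
$w=(p,l')$ is an edge and $u<w<v$. The labels $\nu,\mu,\lambda$ of $u,w,v$
are strictly increasing, and hence linearly independent. We have
\begin{align*}
p+l'&=\mu\mu^T, & p+p'&=\mu\mu^T+\nu\nu^T,\\
l+l'&=\lambda\lambda^T+\mu\mu^T, &
l+p'&=\lambda\lambda^T+\mu\mu^T+\nu\nu^T.
\end{align*}
If a matrix $Q$ has $j$ linearly independent columns and no others, then $Q$
is injective and $Q^T$ is surjective, so $QQ^T$ has rank $j$. The four
matrices above therefore have ranks $1,2,2,3$. By \eqref{eq:inner},
$$
\langle z_v,z_u\rangle=\tfrac14+\tfrac14-\tfrac12-\tfrac18=-\tfrac18.
$$
It follows that the vectors $y_v=\frac13(\sqrt8\,z_v,1)$ form an orthonormal
representation of $G$. With $c=(0,1)$ we have $\langle c,y_v\rangle=\frac13$
for all $v$, so $\vartheta(G)\le9$.
\end{IEEEproof}

\section{Random graphs}\label{sec:random}

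Let $G(n,1/2)$ be the random graph in which each edge is present
independently with probability $1/2$. Its independence number is
$(2+o(1))\log_2n$ with high probability. As far as we know, this is the best
previous lower bound on the length of its nonlinear index codes, even for
$q=2$. The bounds of \cite{hl,grw} that apply to this graph concern
restricted classes of codes.

\begin{theorem}\label{thm:random}
With probability tending to one, $G=G(n,1/2)$ satisfies
$$
\indx_q(G)\ge n-\capa_q(G)\ge
\Big(\frac16-o(1)\Big)\frac{\log_2^2n}{\log_2q}
$$
for all $q\ge2$ simultaneously.
\end{theorem}

This exceeds $\alpha(G)$ by an unbounded factor whenever $q=n^{o(1)}$. Unlike
the results of Section~\ref{sec:constructions}, it says nothing new about
$\beta(G)$.

The proof uses the translation invariance in Prop.~\ref{prop:dual}(b). We
translate a large storage code so that it contains the indicator vectors of
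many independent sets, and then find a sunflower among those sets. Put
$$
t=\log_2n,\qquad w=\lfloor t/3\rfloor,\qquad
M=\lceil2^{w+2}w\ln n\rceil+1.
$$
We need two properties of the random graph, whose proofs are in the appendix.

\begin{lemma}\label{lem:random}
With probability tending to one, $G(n,1/2)$ has both of the following
properties.
\begin{enumerate}
\item[(a)] It has at least $n^w2^{-w(w+1)/2}/w!$ independent sets of size
$w$.
\item[(b)] There do not exist pairwise disjoint sets $Q_1,\dots,Q_M$, each of
size at most $w$, and vertices $v_i\in Q_i$, such that $v_i$ has a neighbor
in $Q_j$ for all $i<j$.
\end{enumerate}
\end{lemma}

We also use the sunflower lemma of Erd\H{o}s and Rado \cite{er}. It states
that a family of more than $w!(M-1)^w$ sets of size $w$ contains $M$ distinct
sets whose pairwise intersections are all equal.

\begin{IEEEproof}[Proof of Thm.~\ref{thm:random}]
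Suppose that $G$ has the properties in Lemma~\ref{lem:random}, and let $\cI$
be its family of independent sets of size $w$. Let $\cC$ be a storage code
over $\zz_q$, and put $\delta=|\cC|/q^n$. For a uniformly random
$a\in\zz_q^V$, each fixed word lies in $\cC+a$ with probability $\delta$. So
there is an $a$ for which
$$
\cF=\{S\in\cI:\ \one_S\in\cC+a\}
$$
has at least $\delta|\cI|$ members. Here $\one_S$ is the indicator vector of
$S$.

Suppose that $|\cF|>w!(M-1)^w$. Then there are distinct
$S_1,\dots,S_M\in\cF$ whose pairwise intersections all equal one set $K$. The
sets $Q_i=S_i\setminus K$ are pairwise disjoint and nonempty. Choose any
$v_i\in Q_i$. For $i<j$, the words $\one_{S_i}$ and $\one_{S_j}$ differ
exactly on $Q_i\cup Q_j$, and in particular at $v_i$. Since $\cC+a$ is a
storage code, they also differ at a neighbor of $v_i$. This neighbor is not
in $Q_i$, because $S_i$ is independent, so it is in $Q_j$. This contradicts
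Lemma~\ref{lem:random}(b).

Hence $\delta|\cI|\le w!(M-1)^w$. We have $\log_2(M-1)=w+O(\log t)$ and
$\log_2w!=O(t\log t)$. With Lemma~\ref{lem:random}(a) this gives
\begin{align*}
\log_2\frac1\delta
&\ge wt-\frac{w(w+1)}2-2\log_2w!-w\log_2(M-1)\\
&=wt-\frac32w^2-O(t\log t)=\frac{t^2}6-O(t\log t).
\end{align*}
The redundancy of $\cC$ is $\log_2(1/\delta)/\log_2q$, and
Prop.~\ref{prop:dual}(a) completes the proof.
\end{IEEEproof}

\appendix
\subsection{Proof of Lemma~\ref{lem:random}}

For (a), let $S$ be a set of $i<w$ vertices. The number of vertices outside
$S$ with no neighbor in $S$ is binomial with mean
$(n-i)2^{-i}\ge(1-o(1))n^{2/3}$. By the Chernoff bound, it is smaller than
$n2^{-i-1}$ with probability $\exp(-\Omega(n^{2/3}))$. There are at most
$n^w=\exp(O(\log^2n))$ sets $S$, so with high probability this happens for
none of them. In that case, choosing vertices one at a time produces at least
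$$
\prod_{i=0}^{w-1}n2^{-i-1}=n^w2^{-w(w+1)/2}
$$
ordered independent $w$-tuples. Dividing by $w!$ proves (a).

For (b), a pair $(Q_i,v_i)$ can be described by a list of $w$ vertices that
begins with $v_i$, with repetitions allowed. So there are at most $n^{wM}$
choices of all the pairs. Fix one choice. For $i<j$, the event that $v_i$ has
a neighbor in $Q_j$ has probability at most $1-2^{-w}$, and it depends only
on edges between $Q_i$ and $Q_j$. These $\binom M2$ events are therefore
independent. By the choice of $M$, the probability that they all occur is at
most
$$
\exp\Big(-2^{-w}\frac{M(M-1)}2\Big)\le\exp(-2wM\ln n)=n^{-2wM}.
$$
By the union bound, (b) fails with probability at most $n^{-wM}$, which tends
to zero.

\end{document}
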